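# Quasi-polynomials, DAHA–Jones polynomials and Hecke modifications along plane curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Macdonald polynomials and their quasi-polynomial extensions describe matrix coefficients of $p$-adic groups after the parameter $q$ has been sent to a limit. We show that for $0<q<1$ they are integrals over $G$-bundles on a two-dimensional disc, modified along a smooth curve, with $q$ recording a local second Chern number. For a singular branch the same integral is the DAHA–Jones polynomial of its knot, for every split simple group and every colour. For $\mathrm{PGL}_N$ this proves, in all ranks, the conjecture of Cherednik and Philipp that DAHA superpolynomials of algebraic knots count torsion-free modules over plane curve singularities.

## 1 Introduction

**1.1.** Macdonald theory meets reductive groups over local fields in a limit where $q$ disappears. The symmetric polynomials then become spherical functions [Ma1], and the nonsymmetric ones become Iwahori matrix coefficients [Io]. The quasi-polynomials of Sahi, Stokman and Venkateswaran [SSV], whose Koornwinder version is due to Stokman [St], yield metaplectic Whittaker functions. This limit says nothing about $q$ itself. It also destroys the $\mathrm{SL}_2(\mathbb Z)$-symmetry of the double affine Hecke algebra (DAHA), from which Cherednik's knot invariants are built.

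We recover both by working over a surface. The parameter $q$ will weight a Chern number, and the generators of $\mathrm{SL}_2(\mathbb Z)$ will be blow-ups.

**1.2.** Let $\mathbb F$ be a finite field, $t=1/\#\mathbb F$ and $0<q<1$. Let $G$ be a split adjoint simple group over $\mathbb F$, with coweight lattice $\Lambda$, Weyl group $W_0$ and dual Coxeter number $h$. Put $V=\mathbb C[\Lambda]^{W_0}$, $A=\mathbb F[[z,\varpi]]$ and $S=\operatorname{Spec}A$.

A *branch* is an irreducible curve $C\subset S$ whose normalisation has residue field $\mathbb F$. A *coloured curve* $D$ is a finite set of branches $C$, each with a dominant coweight $\lambda_C$. Let $X(D)$ be the set of $G$-bundles on $S$, trivialised off $D$, which have relative position $\lambda_C$ to the trivial bundle at the generic point of each $C$.

In Section 3.1 we equip $X(D)$ with a homogeneous measure $\omega$ and a local second Chern number $n:X(D)\to\mathbb Q$. We set
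$$\mathsf m_D=(qt^h)^{n}\,\omega,\qquad Z(D)=\int_{X(D)}\mathsf m_D .$$
Let $B$ be a smooth branch not in $D$. Restriction of bundles to $B$ pushes $\mathsf m_D$ to a spherical measure on the affine Grassmannian over $\mathbb F$. We write $F_B(D)\in V$ for its Satake transform.

**Theorem A.** *Let $C$ be a smooth branch of colour $\lambda$, transversal to $B$. Then $F_B(C)$ is the rescaled Macdonald polynomial*
$$P^\flat_\lambda:=P_\lambda(x;q,t)\big/P_\lambda(t^{-\rho};0,t).$$

Theorem A is proven in Section 3.3. The same section realises the quasi-polynomials $E^{\mathcal O}_y$ with equal Hecke parameters as integrals over Schubert cells (Theorem 3.4).

**1.3.** Put $\theta_\lambda=q^{(\lambda,\lambda)/2}t^{\rho(\lambda)}$. The DAHA–Jones polynomials [Ch2, CD] and Newton pairs are recalled in Section 2.2.

**Theorem B.** *Let $C$ be a branch of colour $\lambda$ with Newton pairs $(r_1,s_1),\dots,(r_\ell,s_\ell)$, and let $JD_C(\lambda;q,t)$ be the corresponding DAHA–Jones polynomial. Then*
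$$Z(C)=P^\flat_\lambda(t^{-\rho})\;\theta_\lambda^{\,\sigma}\;JD_C(\lambda;q,t),\qquad \sigma=\sum_{i=1}^{\ell}r_is_i\,(r_{i+1}\cdots r_\ell)^2 .$$

The proof, in Section 5, rests on two rules from Section 4: one for adding a smooth branch and one for blowing up. These rules also compute $Z(D)$ for curves with several branches.

**1.4.** Let $R$ be the local ring of a branch $C$, let $O$ be its normalisation, and put $\delta=\dim_{\mathbb F}O/R$. An $R$-submodule $M\subset O^c$ is *standard* if $OM=O^c$. Write $d(M)=\dim_{\mathbb F}O^c/M$, and let $\operatorname{rk}M$ be the minimal number of generators of $M$.

Let $\mathcal H_C(\omega_c;q,t,a)$ be the DAHA superpolynomial of [CD] for the column with $c$ boxes. It is the polynomial in $a$ which, at $a=-t^N$ and for all large $N$, gives the DAHA–Jones polynomial of $\mathrm{PGL}_N$ and $\omega_c$, rescaled by a monomial to have constant term $1$.

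**Theorem C.** *For every branch $C$ over $\mathbb F$, every $c\ge1$ and $t=1/\#\mathbb F$,*
$$\mathcal H_C(\omega_c;q,t,a)=q^{c\delta}t^{c^2\delta}\sum_{M\ \mathrm{standard}}q^{-d(M)}\prod_{j=c}^{\operatorname{rk}M-1}(1+at^{-j}).$$

This is the conjecture of Cherednik and Philipp ([CP1] for $c=1$, [CP2] for all $c$), written with products in place of their sums over flags of modules. It is proven in Section 6. It shows that the number of standard modules with given $d$ and $\operatorname{rk}$ is a polynomial in $\#\mathbb F$ depending only on the Newton pairs. For the cusp and $c=1$, the module $O$ and the $t^{-1}$ free modules give $1+qt+aq$.

**1.5.** For torus knots and $c=1$, the conjecture can be approached through Piontkowski's cells [Pi], the formula of Gorsky and Neguţ [GN], and Mellit's rational shuffle theorem [Me]. For general tame branches, Kivinen and Tsai [KT] counted the points of compactified Jacobians, which concerns $c=1$ and $q=1$. We know of no earlier proof of the general case, and of no earlier form of Theorem B for other groups or colours.

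Several ingredients are borrowed.

- Groups over two-dimensional local fields were linked to the DAHA by Kapranov [Ka1]; see also [BK].
- Section 3.2 is a Gindikin–Karpelevich calculation. The appearance of Yang–Baxter elements in such calculations is known [NN].
- Blow-ups were used by Kapranov [Ka2] to count $G$-bundles, and by Maulik [Mau] to prove the Oblomkov–Shende conjecture. Our induction is in the spirit of Maulik's.

A different geometric model for Macdonald polynomials, by coherent cohomology, is given in [BFS]. We do not treat unequal Hecke parameters, nor the Hilbert schemes and link homology of [ORS].

## 2 Preliminaries

### 2.1 The double affine Hecke algebra

We follow the conventions of [St], with the lattice $\Lambda$ in place of the coroot lattice and with all Hecke parameters equal to $k=t^{1/2}$. See [Ch1, Ma2] for this extended setting.

Let $\rho$ be the half-sum of the positive roots. The invariant form on $\Lambda$ is normalised by
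$$\sum_{\alpha>0}\alpha(\lambda)\alpha(\mu)=h\,(\lambda,\mu). \tag{2.1}$$
Put $W=W_0\ltimes\Lambda$. The simple affine roots are $\alpha_0,\dots,\alpha_r$, and $\Pi(w)$ is the set of positive affine roots made negative by $w$. An affine root $a$ with gradient $\bar a$ has coroot
$$a^\vee=\big(\bar a^\vee,\ a(0)(\bar a^\vee,\bar a^\vee)/2\big).$$
For a character $\gamma$ of $\Lambda$ put $\gamma^{(\beta,d)}=q^d\gamma^\beta$. We regard $q^\lambda$ and $t^\rho$ as the characters $q^{(\lambda,\cdot)}$ and $t^{\rho(\cdot)}$. Translation by $\lambda$ acts on characters as multiplication by $q^\lambda$.

The algebra $\mathbb H$ is generated by $T_w$ ($w\in W$) and $x^\mu$ ($\mu\in\Lambda$), and it acts on $\mathbb C[\Lambda]$. Let $\boldsymbol\delta$ be the anti-involution that fixes $T_1,\dots,T_r$ and exchanges $x^\mu$ with $Y^{-\mu}$. The Macdonald polynomials $P_\lambda\in V$ are monic and satisfy
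$$f(Y)P_\lambda=f(q^{-\lambda}t^{-\rho})P_\lambda\qquad(f\in V).$$
These joint eigenvalues are pairwise distinct.

A vector $v$ in an $\mathbb H$-module has *weight* $\gamma$ if $Y^\mu v=\gamma^{-\mu}v$ for all $\mu$. Suppose this holds and $\zeta=\gamma^{\alpha_j^\vee}\ne1$. Applying $\boldsymbol\delta$ to the cross relations shows that
$$\Big(\boldsymbol\delta(T_j)-\frac{k-k^{-1}}{1-\zeta}\Big)v\quad\text{has weight } s_j\gamma. \tag{2.2}$$
Likewise $\boldsymbol\delta(T_\pi)^{-1}v$ has weight $\pi\gamma$ when $\pi$ has length zero.

### 2.2 DAHA–Jones polynomials

Let $\mathbb H^\natural$ be the centraliser of $T_1,\dots,T_r$. It contains $V$ and acts on $V$. It is preserved by Cherednik's automorphisms $\tau_+,\tau_-$, which lift $\begin{pmatrix}1&1\\0&1\end{pmatrix}$ and $\begin{pmatrix}1&0\\1&1\end{pmatrix}$. We use two standard facts [Ch1, Chapter 3].

**(a)** Define $\Gamma\in\operatorname{End}V$ by $\Gamma P_\lambda=\theta_\lambda^{-1}P_\lambda$. For $H\in\mathbb H^\natural$, the element $\tau_-(H)$ acts on $V$ as $\Gamma H\Gamma^{-1}$.

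**(b)** The bilinear form on $V$ given by
$$\langle f,P_\mu\rangle=P_\mu(t^{-\rho})\,f(q^{-\mu}t^{-\rho})$$
is symmetric and nondegenerate. The adjoint of $H\in\mathbb H^\natural$ is $\varphi(H)$, where $\varphi$ is $\boldsymbol\delta$ composed with the diagram automorphism $-w_0$. Moreover $\varphi\tau_-\varphi=\tau_+$.

For coprime $r,s>0$, let $\gamma_{r,s}$ be a word in $\tau_\pm$ whose matrix has first column $(r,s)^T$. Its effect on $V\subset\mathbb H^\natural$ does not depend on the choice of word. Given pairs $(r_i,s_i)$ for $1\le i\le\ell$, define elements of $V$ by
$$f_\ell=P_\lambda/P_\lambda(t^{-\rho}),\qquad f_{i-1}=\gamma_{r_i,s_i}(f_i)\cdot1 .$$
The DAHA–Jones polynomial of [CD] is $JD(\lambda;q,t)=f_0(t^{-\rho})$.

Newton pairs of a branch $C=C_0$ are defined in any characteristic as follows. Start with a smooth branch $B_0\ne C$. Given $C_{i-1}$ and $B_{i-1}$, choose a smooth branch $B'\neq C_{i-1}$ transversal to $B_{i-1}$. Write the intersection numbers as
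$$(C_{i-1}\cdot B_{i-1},\ C_{i-1}\cdot B')=m_i\,(r_i,s_i),\qquad \gcd(r_i,s_i)=1.$$
Keep blowing up the point on the strict transform of $C_{i-1}$, for as long as it is a node of the total transform of $B_{i-1}\cup B'$. This runs Euclid's algorithm. It ends with a strict transform $C_i$ meeting the last exceptional curve $B_i$, with $C_i\cdot B_i=m_i$.

By resolution of singularities we reach $m_\ell=1$ for some $\ell$. Then $m_i=r_{i+1}\cdots r_\ell$. For a branch with a Puiseux expansion, the usual choices of $B'$ give the usual Newton pairs.

### 2.3 Hecke algebras of measures

Let $T\subset G$ be a split maximal torus, and let $U^\pm$ be the unipotent subgroups of the positive and negative roots. Let $\mathrm{Gr}$ and $\mathrm{Fl}$ be the affine Grassmannian and the affine flag variety in the variable $z$. We take the Iwahori subgroup $I$ to be the preimage of $TU^-$. Thus the affine root $\alpha+m$ belongs to the root group of $-\alpha$ with coefficient $z^m$, and translation by $\mu$ is represented by $z^\mu$.

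The finitely supported $I$-invariant measures on $\mathrm{Fl}(\mathbb F)$ form an algebra under convolution. A basis is given by the uniform probability measures $\mathsf T_w$ on the Schubert cells, and $(\mathsf T_j-1)(\mathsf T_j+t)=0$. Hence
$$\iota(\mathsf T_w)=k^{\ell(w)}\boldsymbol\delta(T_w)^{-1}$$
defines a homomorphism to $\mathbb H$. For dominant $\lambda$ it sends the translation by $\lambda$ to $t^{\rho(\lambda)}x^\lambda$.

The Satake transform of a finitely supported $G(\mathbb F[[z]])$-invariant measure $\mathsf m$ on $\mathrm{Gr}(\mathbb F)$ is
$$\operatorname{Sat}(\mathsf m)=\sum_\mu \mathsf m\big(U^+(\mathbb F((z)))\,z^\mu\big)\,t^{\rho(\mu)}x^\mu .$$
It is an algebra isomorphism onto $V$, and its value at $t^{-\rho}$ is the total mass.

Let $\mathbf e$ be the idempotent symmetriser of the finite Hecke algebra. By Macdonald's formula [Ma1], the uniform probability measure on $\mathrm{Gr}^\lambda(\mathbb F)$ has transform
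$$\mathbf e\cdot t^{\rho(\lambda)}x^\lambda=P_\lambda(x;0,t)/P_\lambda(t^{-\rho};0,t).$$
Consequently, if $\mathsf h$ is an $I$-invariant measure on $\mathrm{Fl}(\mathbb F)$, the spherical average of its image in $\mathrm{Gr}(\mathbb F)$ has Satake transform
$$\mathbf e\,\iota(\mathsf h)\cdot1. \tag{2.3}$$

### 2.4 Indices of lattices

For a branch $C=\{f=0\}$, let $\hat A_C$ be the completion of the discrete valuation ring $A_{(f)}$. Its residue field $K_C$ is a local field, with ring of integers $O_C$. The rings $\hat A_C/f^N\cong K_C[f]/f^N$ are locally compact.

Let $M$ be a finitely generated $A$-module supported on $D$, and put $M_\eta=\bigoplus_C M\otimes\hat A_C$. The map $M\to M_\eta$ has finite kernel and compact open image. Given a Haar measure on $M_\eta$, let $\operatorname{vol}M$ be the order of the kernel times the measure of the image. This is multiplicative in short exact sequences.

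Let $L,L'$ be $A$-lattices that agree off $D$, and let $L''\subset L\cap L'$ be a third such lattice. A *relative measure* for $(L,L')$ is a quotient of Haar measures on $(L/L'')_\eta$ and $(L'/L'')_\eta$. This notion does not depend on $L''$. It defines the *index*
$$[L:L']=\operatorname{vol}(L/L'')\big/\operatorname{vol}(L'/L'').$$
Relative measures compose, and indices multiply accordingly.

We give $f^j\hat A_C/f^{j+1}\hat A_C=f^jK_C$ the Haar measure for which $f^jO_C$ has volume $1$. Consider $\hat A_C$-lattices spanned by vectors $f^je$, where $e$ runs through a Chevalley basis of $\mathfrak g=\operatorname{Lie}G$. Every pair of them then has a *standard* relative measure.

## 3 The measure attached to a coloured curve

### 3.1 Definition

Let $\mathrm{Gr}_C^\lambda$ be the orbit of $f^\lambda$ under $G(\hat A_C)$ in $G(\hat A_C[1/f])/G(\hat A_C)$. It is a $K_C$-analytic manifold.

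A $G$-bundle on the punctured spectrum of $A$ extends uniquely to $S$ [CS, Theorem 6.13]. The extension is trivial by Lang's theorem and Hensel's lemma. Therefore
$$X(D)=\prod_{C\in D}\mathrm{Gr}_C^{\lambda_C},$$
and every $\mathcal P\in X(D)$ has a frame in $G(A[1/f_D])$, where $f_D$ is an equation of $D$.

A bar denotes reduction from $G(\hat A_C)$ to $G(K_C)$. For $g\in G(O_C)\,a\,U^-(K_C)$ with $a\in T(K_C)$, let $\nu(g)\in\Lambda$ be the valuation of $a$. The stabiliser of $f^\lambda$ reduces onto the parabolic subgroup $G_\lambda^-(K_C)$, whose roots are the $\alpha$ with $\alpha(\lambda)\le0$. Put $\mathfrak l_0=\mathfrak g(\hat A_C)$ and $\mathfrak l_\lambda=\operatorname{Ad}(f^\lambda)\mathfrak l_0$.

**Lemma 3.1.** *Let $b\in G(\hat A_C)$ fix $f^\lambda$, and put $e=(\lambda,\nu(\bar b))$. Then $b$ scales volumes by $t^{he}$ on the tangent space $\mathfrak l_0/(\mathfrak l_0\cap\mathfrak l_\lambda)$. Push-forward by $b$ multiplies the standard relative measure of $(\mathfrak l_0,\mathfrak l_\lambda)$ by $t^{-2he}$.*

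*Proof.* These factors are continuous homomorphisms to $\mathbb R_{>0}$. They are trivial on unipotent elements and on compact subgroups, so we may assume $b\in T(K_C)$. Each positive root $\alpha$ occurs $\alpha(\lambda)$ times in the tangent space. The quotient $\mathfrak l_\lambda/(\mathfrak l_0\cap\mathfrak l_\lambda)$ has the opposite weights. Now use (2.1). ∎

Let $G_C^0\subset G(\hat A_C)$ be the preimage of $G(O_C)$. It acts transitively on $\mathrm{Gr}_C^\lambda$, by the Iwasawa decomposition. By Lemma 3.1 its stabiliser preserves both measures in that lemma, so the following definition makes sense.

**Definition 3.2.**

1. The measure $\omega$ on $\mathrm{Gr}_C^\lambda$ is the $G_C^0$-invariant density which at $f^\lambda$ is the standard Haar measure on the tangent space, divided by the standard volume of $(G/G_\lambda^-)(K_C)$. On $X(D)$ we take the product measure.
2. Write the components of $\mathcal P\in X(D)$ as $\kappa_Cf_C^{\lambda_C}$ with $\kappa_C\in G_C^0$. Transport the standard relative measures by the $\kappa_C$, and define $n(\mathcal P)$ by
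$$[\mathfrak g(A):\operatorname{ad}\mathcal P]=t^{-2h\,n(\mathcal P)}.$$

Both $\omega$ and $n$ are $G(A)$-invariant. The $G(A)$-orbits are open, so $n$ is locally constant.

Frames of points of $X(D)$ have bounded poles. Hence their restrictions to a smooth branch $B\notin D$ lie in a finite subset of $\mathrm{Gr}(\mathbb F)$. So $F_B(D)$ is defined as soon as $Z(D)<\infty$, and then $Z(D)=F_B(D)(t^{-\rho})$.

### 3.2 Integration over Schubert cells

Take $C=\{z=0\}$ and $B=\{\varpi=0\}$, and put $K=\mathbb F((\varpi))$, $O=\mathbb F[[\varpi]]$. By properness $\mathrm{Fl}(K)=\mathrm{Fl}(O)$, so there is a reduction map $p\mapsto\bar p$ to $\mathrm{Fl}(\mathbb F)$. On $\mathrm{Gr}$ it is restriction of bundles to $B$.

For $w\in W$ choose a lift $\dot w$ defined over $\mathbb F((z))$. The Schubert cell $\mathcal C_w\subset\mathrm{Fl}(K)$ consists of the points $p=u\dot w$, with $u$ in the pro-unipotent radical of $I(K)$. The root groups of $\Pi(w^{-1})$ give coordinates on $\mathcal C_w$. Let $dp$ be the Haar measure in these coordinates for which the integral points have mass $1$.

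Write $u\dot w=\kappa b$ with $\kappa\in G(A[1/z])$ and $b\in I(K)$. Let $\nu(p)$ be the valuation of the $T$-component of $b$. Define $n(p)$ by
$$[\mathfrak g(A):\operatorname{Ad}(\kappa)\mathfrak g(A)]=t^{-2h\,n(p)},$$
using the standard relative measure transported by $u$.

For a character $\gamma$, let $\mathsf e_w^\gamma$ be the push-forward to $\mathrm{Fl}(\mathbb F)$ of
$$(qt^h)^{n(p)}\,(\gamma t^\rho)^{\nu(p)}\,dp ,$$
whenever this is absolutely integrable. It is $I$-invariant. If $w$ has length zero, then $\mathsf e^\gamma_w=\mathsf T_w$.

**Proposition 3.3.** *Let $\ell(s_jw)>\ell(w)$ and $\zeta=\gamma^{(w^{-1}\alpha_j)^\vee}$. If $\mathsf e_w^\gamma$ is defined and $|\zeta|<1$, then $\mathsf e_{s_jw}^\gamma$ is defined and*
$$\mathsf e^\gamma_{s_jw}=\Big(\mathsf T_j+\frac{(1-t)\zeta}{1-\zeta}\Big)\mathsf e^\gamma_w .$$

*Proof.* Put $\mu=w(0)$ and $(w^{-1}\alpha_j)^\vee=(\beta,d)$. Thus $d=\alpha_j(\mu)(\bar\alpha_j^\vee,\bar\alpha_j^\vee)/2$.

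Let $u_{\pm j}$ parametrise the root groups of $\pm\alpha_j$. Each point of $\mathcal C_{s_jw}$ is uniquely $p'=g_cp$, where $g_c=u_j(c)\dot s_j$, $c\in K$ and $p\in\mathcal C_w$. Moreover $dp'=dc\,dp$.

Let $\xi$ be an interior point of the wall $\alpha_j=0$ of the fundamental alcove, and let $\mathfrak p$ be its parahoric lattice over $A$. Both $\mathfrak p$ and $\mathfrak g(A)$ are $I$-stable, and unipotent elements preserve Haar measures. So $\mathfrak p$ may replace $\mathfrak g(A)$ as the first lattice in the definition of $n$. Since $g_c$ preserves the $K[[z]]$-span of $\mathfrak p$, it carries the relative measure at $p$ to the relative measure at $p'$.

If $|c|\le1$, then $g_c$ is integral and preserves $\mathfrak p$. Hence $n(p')=n(p)$, $\nu(p')=\nu(p)$ and $\bar p'=\bar g_c\bar p$. These $c$ contribute $\mathsf T_j\mathsf e_w^\gamma$.

Now let $|c|=t^{-m}$ with $m\ge1$. In $\mathrm{SL}_2$ we have
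$$g_c=u_{-j}(c^{-1})\,b,\qquad b=\operatorname{diag}(c,c^{-1})\,u_j(-c^{-1}).$$
The first factor is integral and reduces to $1$, while $b\in I(K)$ preserves $\mathcal C_w$. Hence $\bar p'=\overline{bp}$. The diagonal part of $b$ has valuation $m\bar\alpha_j^\vee$, so $\nu(p')=\nu(bp)+m\beta$.

The diagonal part scales volumes on $\mathfrak p$, relative to $\operatorname{Ad}(z^\mu)\mathfrak g(A)$, by $|c|$ to the power
$$\sum_{\alpha}\alpha(\bar\alpha_j^\vee)\big(\lfloor\alpha(\xi)\rfloor-\alpha(\mu)\big)=2h\,(\xi-\mu,\bar\alpha_j^\vee)=-2hd .$$
The sum is over all roots. The fractional parts of the $\alpha(\xi)$ cancel, because they are invariant under the reflection in $\bar\alpha_j$. It follows that $n(p')=n(bp)+md$.

Finally, the sum of the roots in $\Pi(w^{-1})$ is $\hat\rho-w\hat\rho$, where $\hat\rho$ is the affine Weyl vector. So the Jacobian of $b$ on $\mathcal C_w$ is $|c|^{1-\rho(\beta)-hd}$.

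The set $|c|=t^{-m}$ has measure $(1-t)t^{-m}$. After substituting $bp$ for $p$, it contributes $\mathsf e_w^\gamma$ multiplied by
$$(1-t)\,t^{-m}\;t^{m(1-\rho(\beta)-hd)}\,(qt^h)^{md}\,(\gamma t^\rho)^{m\beta}=(1-t)\zeta^m .$$
Sum over $m\ge1$. ∎

### 3.3 Quasi-polynomials and Macdonald polynomials

The map $\iota$ sends the factor in Proposition 3.3 to $k$ times the operator in (2.2). By induction on length we obtain:

$$\text{if $v$ has weight $\gamma$ and $|\gamma^{a^\vee}|<1$ for all $a\in\Pi(w)$, then $\iota(\mathsf e_w^\gamma)v$ has weight $w\gamma$.} \tag{3.1}$$

Also $\mathsf e^\gamma_w$ equals $\mathsf T_w$ plus a combination of $\mathsf T_{w'}$ with $w'<w$.

The next theorem uses the notation of [St]. There $\mathcal O$ is an orbit of the non-extended affine Weyl group, $c=c^{\mathcal O}$ is its point in the closed fundamental alcove, and $\mathbf g_y$ is the shortest element sending $c$ to $y$. The scalars $k_w(c)$ are explicit powers of $k$.

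**Theorem 3.4.** *Let $\mathfrak t\in\mathbf T'_{\mathcal O}$ and $y\in\mathcal O$. Put $w=\mathbf g_y$ and $\gamma=\mathfrak s_{\mathcal O}\mathfrak t$. If $|\gamma^{a^\vee}|<1$ for all $a\in\Pi(w)$, then in the quasi-polynomial representation*
$$\iota(\mathsf e^\gamma_w)\,x^c=k^{\ell(w)}k_w(c)\,E_y^{\mathcal O}(x;\mathfrak t).$$

*Proof.* The vector $x^c$ has weight $\gamma$ [St, Lemma 5.1], so the left side has weight $w\gamma$ by (3.1). Up to terms indexed by $w'<w$, the element $\iota(\mathsf e_w^\gamma)$ is $k^{\ell(w)}\boldsymbol\delta(T_{w^{-1}})$. By [St, Proposition 5.5], the left side therefore has leading term $k^{\ell(w)}k_w(c)x^y$. These two properties characterise the right side [St, Theorem 4.9]. ∎

*Proof of Theorem A.* Choose coordinates with $C=\{z=0\}$ and $B=\{\varpi=0\}$. Let $w\in W$ be the shortest element with $w(0)=\lambda$, and take $\gamma=t^{-\rho}$, the weight of $1\in\mathbb C[\Lambda]$.

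Since $w$ is minimal in $wW_0$, every $a\in\Pi(w)$ has $\bar a<0$ and $a(0)>0$. Hence $0<\gamma^{a^\vee}<1$.

The cell $\mathcal C_w$ maps isomorphically onto the fibre of $\mathrm{Gr}_C^\lambda\to(G/G_\lambda^-)(K)$ through $z^\lambda$. The two definitions of $n$ agree on this fibre. So $\mathsf m_C$ is the $G(O)$-average of $(qt^h)^n dp$, and (2.3) gives
$$F_B(C)=\mathbf e\,\iota(\mathsf e^\gamma_w)\cdot1 .$$
By (3.1) this is a joint eigenfunction of the $f(Y)$ with $f\in V$, since these commute with $\mathbf e$. Its leading part is the transform of the uniform probability measure on $\mathrm{Gr}^\lambda(\mathbb F)$. Hence it equals $P_\lambda^\flat$. ∎

## 4 Two rules

### 4.1 Adding a smooth branch

Write $B_\mu$ for a smooth branch $B$ with colour $\mu$.

**Proposition 4.1.** *If $B\notin D$ is smooth and $Z(D)<\infty$, then*
$$Z(D\cup B_\mu)=\langle F_B(D),P^\flat_\mu\rangle .$$

*Proof.* Fix $\mathcal P\in X(D)$ with frame $g\in G(A[1/f_D])$. Then $g\in G(\hat A_B)$, and $\bar g\in G(K_B)$ represents $\mathcal P|_B$. The points of $X(D\cup B_\mu)$ over $\mathcal P$ are the $gp$ with $p\in\mathrm{Gr}_B^\mu$.

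Write $p=\kappa f_B^\mu$ and $g\kappa=\kappa'b$, where $\kappa,\kappa'\in G_B^0$ and $b$ fixes $f_B^\mu$. Put $e=(\mu,\nu(\bar g\bar\kappa))$. Lemma 3.1 and the multiplicativity of indices give
$$d\omega(gp)=t^{he}\,d\omega(p),\qquad n(gp)=n(\mathcal P)+n(p)-e .$$
Thus $\mathsf m_{D\cup B_\mu}$ is $q^{-e}$ times the product of $\mathsf m_D$ and $\mathsf m_{B_\mu}$.

The measure $\mathsf m_{B_\mu}$ is $G(A)$-invariant, and $G(A)$ surjects onto $G(O_B)$ because $B$ is smooth. We may therefore replace $q^{-e}$ by its average over $\bar\kappa\in G(O_B)$.

Apply the anti-automorphism of $G$ that fixes $T$ and exchanges $U^\pm$. It shows that $\nu(\bar g\bar\kappa)$ is distributed as the $U^+$-Iwasawa component of a uniform point in the spherical orbit of $\bar g$. So the average of $q^{-e}$ is the Satake transform of that uniform measure, evaluated at $q^{-\mu}t^{-\rho}$. Integration over $\mathcal P$ gives
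$$Z(D\cup B_\mu)=Z(B_\mu)\,F_B(D)(q^{-\mu}t^{-\rho}).$$
By Theorem A, $Z(B_\mu)=P_\mu^\flat(t^{-\rho})$. ∎

### 4.2 Blowing up

Let $\widetilde S\to S$ be the blow-up of the closed point, with exceptional curve $E\cong\mathbb P^1$. The strict transform $\widetilde D$ meets $E$ in rational points $p_1,\dots,p_s$. Let $A_i$ be the completed local ring at $p_i$, and let $D_i$ be the coloured germ of $\widetilde D$ there. Write $m_C$ for the multiplicity of $C$, and put
$$\Theta=\prod_{C\in D}\theta_{\lambda_C}^{\,m_C^2}.$$

**Proposition 4.2.** *Suppose that all $Z(D_i)$ are finite, and put*
$$F=\Theta\cdot\Gamma\Big(\prod_iF_E(D_i)\Big).$$
*Then $Z(D)=F(t^{-\rho})$. If $B$ is a smooth branch tangent to no branch of $D$, then $F_B(D)=F$.*

*Proof.* The blow-up changes neither $\hat A_C$ nor $O_C$, so $X(D)=\prod_iX(D_i)$. A point of this set defines a bundle $\mathcal P$ on $S$ and a bundle $\mathcal P'$ on $\widetilde S$, trivialised off $\widetilde D$. The two agree off $E$.

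*Step 1: comparison of the measures.* We claim that
$$\mathsf m_D=\Theta\,(qt^h)^{-\varepsilon(\mathcal P')}\prod_i\mathsf m_{D_i}, \tag{4.1}$$
where $\varepsilon(\mathcal P')$ depends only on the isomorphism class of $\mathcal P'$ as an abstract $G$-bundle.

Put $L'=\operatorname{ad}\mathcal P'$ and $L_0'=\mathfrak g\otimes\mathcal O_{\widetilde S}$. Then $L=\operatorname{ad}\mathcal P$ is the reflexive hull of $H^0(L')$. Choose a coherent subsheaf $L''\subset L_0'\cap L'$ that agrees with both off $\widetilde D$. We have $H^0(L_0')=\mathfrak g(A)$ and $H^1(L_0')=0$. For any fixed relative measure, the long exact sequences of $L''\subset L_0'$ and $L''\subset L'$ give
$$\prod_i[L'_0\otimes A_i:L'\otimes A_i]=[\mathfrak g(A):L]\cdot\#\big(L/H^0(L')\big)\cdot\#H^1(L').$$
Define $\varepsilon(\mathcal P')$ by setting the product of the last two factors equal to $t^{-2h\varepsilon(\mathcal P')}$.

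The standard measures on $S$ and $\widetilde S$ use different equations $f,\tilde f$ of a branch $C$. The quotient $f/\tilde f$ is the $m_C$-th power of an equation of $E$, so it has valuation $m_C^2$ in $K_C$. Hence the measure on $f^jK_C$ defined by $f$ is $t^{-jm_C^2}$ times the one defined by $\tilde f$.

Put $\lambda=\lambda_C$. Summing over $j$ and using (2.1), we see that passing from $\tilde f$ to $f$ adds $m_C^2(\lambda,\lambda)/2$ to $n$. It also multiplies $\omega$ by
$$t^{-m_C^2\sum_{\alpha>0}\alpha(\lambda)(\alpha(\lambda)-1)/2}=t^{-m_C^2\left(h(\lambda,\lambda)/2-\rho(\lambda)\right)} .$$
The combined effect on $(qt^h)^n\omega$ is the factor $\theta_\lambda^{m_C^2}$. This proves (4.1).

In the next two steps, "law" means the push-forward of $\prod_i\mathsf m_{D_i}$ to a set of isomorphism classes.

*Step 2: the law of $\mathcal P'|_E$ depends only on $\prod_iF_E(D_i)$, and linearly so.* This law arises from the trivial bundle on $\mathbb P^1$ by applying, at each $p_i$, the Hecke operator with Satake transform $F_E(D_i)$.

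By the Birkhoff decomposition, every generically trivial $G$-bundle on $\mathbb P^1$ is induced from $\mathcal O(1)$ by a coweight. So $\mathrm{PGL}_2(\mathbb F)$ fixes every isomorphism class, while it permutes $\mathbb P^1(\mathbb F)$ transitively. Hecke operators on isomorphism classes are therefore independent of the rational point at which they act. At a single point they compose by convolution, which proves the claim.

*Step 3: the law of $\mathcal P'$ is a fixed linear function of the law of $\mathcal P'|_E$.* Let $E_m$ be the $m$-th thickening of $E$, with $E_1=E$. The extensions of a bundle $\mathcal Q$ on $E_m$ to $E_{m+1}$ form a torsor under the finite group
$$H_m=H^1\big(E,\operatorname{ad}\mathcal Q|_E\otimes\mathcal O(m)\big).$$
We show that the law on $E_{m+1}$ comes from the law on $E_m$ by choosing an extension uniformly at random.

Let $e$ be a local equation of $E$. Let $\mathcal K_m\subset\prod_iG(A_i)$ be the compact group of elements congruent to $1$ modulo $e^m$. It preserves $\prod_i\mathsf m_{D_i}$.

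The bundle $\mathcal P'|_{E_{m+1}}$ is glued from the trivial bundle off the $p_i$ and local bundles at the $p_i$. An element of $\mathcal K_m$ multiplies the transition functions on the left. It thus leaves $\mathcal P'|_{E_m}$ unchanged, and translates the extension by its image under
$$\mathcal K_m\twoheadrightarrow\bigoplus_i\mathfrak g\otimes e^mA_i/e^{m+1}A_i\longrightarrow H_m .$$
The second arrow regards a regular element of the trivial bundle as a Čech cocycle on the punctured discs at the $p_i$. Since $H^1(E,\mathfrak g\otimes\mathcal O(m))=0$, every such cocycle is the sum of a regular element and a section defined off the $p_i$. So the arrow is surjective. Averaging over $\mathcal K_m$ gives the uniform choice.

For a given $\mathcal P'|_E$, the groups $H_m$ vanish for large $m$, and from then on isomorphisms extend to all thickenings. By Grothendieck's existence theorem, the class of $\mathcal P'$ is determined on a finite thickening. This proves Step 3.

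*Step 4: identification of the linear map.* Suppose $B$ is tangent to no branch of $D$. Its strict transform $\widetilde B\cong B$ then misses $\widetilde D$, so $\mathcal P'|_{\widetilde B}$ is the trivial bundle with its given trivialisation. The spherical orbit of $\mathcal P|_B$ is therefore the relative position of $\mathcal P|_B$ and $\mathcal P'|_{\widetilde B}$. This depends only on the isomorphism class of $\mathcal P'$.

By Steps 1–3,
$$F_B(D)=\Theta\cdot\mathcal L\Big(\prod_iF_E(D_i)\Big),$$
where $\mathcal L$ does not depend on $D$. It is an additive and positively homogeneous map on nonnegative spherical measures, a priori with possibly infinite values.

Apply this to a smooth branch of colour $\lambda$ transversal to $B$. Its strict transform is smooth and transversal to $E$. Theorem A gives $P^\flat_\lambda=\theta_\lambda\mathcal L(P^\flat_\lambda)$.

The measure with transform $P_\lambda^\flat$ gives positive mass to $\mathrm{Gr}^\lambda(\mathbb F)$. So $\mathcal L$ is finite on each orbit, and it extends linearly to $V$. As the $P_\lambda^\flat$ form a basis, $\mathcal L=\Gamma$.

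The same argument applied to the total mass needs no auxiliary branch $B$, and it gives $Z(D)=F(t^{-\rho})$. ∎

**Corollary 4.3.** *For every coloured curve $D$, the integral $Z(D)$ is finite. It is a rational function of fractional powers of $q$ and $t$ which depends only on the coloured embedded resolution graph of $D$.*

*Proof.* After finitely many blow-ups the branches are smooth and disjoint. So finiteness follows from Theorem A and Proposition 4.2.

Proposition 4.2 expresses $Z(D)$ through the $F_E(D_i)$. If $D_i$ is a single smooth branch transversal to $E$, Theorem A gives $F_E(D_i)$. Otherwise $F_E(D_i)$ is determined by the numbers $Z(D_i\cup E_\mu)$, by Proposition 4.1 and nondegeneracy. This recursion follows the embedded resolution of $D$ and therefore terminates. The field $\mathbb F$ enters it only through $t$. ∎

## 5 DAHA–Jones polynomials as integrals

Fix a branch $C$ of colour $\lambda$, and transversal smooth branches $B,B'$ different from $C$. Define a linear operator $H_C^{B,B'}$ on $V$ by
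$$H_C^{B,B'}P^\flat_\nu=F_B(C\cup B'_\nu).$$
Taking $\nu=0$ gives $H_C^{B,B'}\cdot1=F_B(C)$. By Proposition 4.1,
$$\big\langle H_C^{B,B'}P^\flat_\nu,\,P^\flat_\mu\big\rangle=Z(C\cup B'_\nu\cup B_\mu).$$
The right side is unchanged when $B_\mu$ and $B'_\nu$ are exchanged. Hence
$$H_C^{B',B}\ \text{ is the adjoint of }\ H_C^{B,B'}. \tag{5.1}$$

**Proposition 5.1.** *Let $(C\cdot B,\,C\cdot B')=m(r,s)$ with $r,s$ coprime. Let $C_1$ and $B_1$ be the strict transform and the last exceptional curve produced by the blow-ups of Section 2.2. Then $H_C^{B,B'}$ is the action on $V$ of*
$$\theta_\lambda^{\,m^2rs}\;\gamma_{r,s}\big(F_{B_1}(C_1)\big).$$

*Proof.* We use induction on $r+s$. The multiplicity of $C$ is $m\min(r,s)$. Blow up once, and recall that $\theta_\nu P^\flat_\nu=\Gamma^{-1}P_\nu^\flat$.

*Case $r=s=1$.* The strict transforms of $C$, $B$ and $B'$ meet $E$ in three distinct points. Proposition 4.2 and Theorem A give
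$$F_B(C\cup B'_\nu)=\theta_\lambda^{m^2}\theta_\nu\,\Gamma\big(F_E(\widetilde C)\,P^\flat_\nu\big).$$
So $H_C^{B,B'}=\theta_\lambda^{m^2}\,\Gamma\,F_E(\widetilde C)\,\Gamma^{-1}$. By (a), this is $\theta_\lambda^{m^2}\tau_-(F_E(\widetilde C))$. The first column of $\tau_-$ is $(1,1)^T$.

*Case $s>r$.* Now $C$ is tangent to $B'$ and not to $B$. The curves $\widetilde C$ and $\widetilde B'$ pass through the same point of $E$, and
$$(\widetilde C\cdot E,\ \widetilde C\cdot\widetilde B')=m(r,s-r).$$
Proposition 4.2 gives
$$H_C^{B,B'}=\theta_\lambda^{m^2r^2}\;\Gamma\,H_{\widetilde C}^{E,\widetilde B'}\,\Gamma^{-1}. \tag{5.2}$$
Apply the induction hypothesis and (a). The claim follows because $\tau_-$ sends $(r,s-r)^T$ to $(r,s)^T$, and $r^2+r(s-r)=rs$.

*Case $r>s$.* By induction, $H_{\widetilde C}^{\widetilde B,E}$ is the action of
$$H=\theta_\lambda^{m^2(r-s)s}\,\gamma_{r-s,s}\big(F_{B_1}(C_1)\big)\in\mathbb H^\natural .$$
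By (5.1) and (b), $H_{\widetilde C}^{E,\widetilde B}$ is the action of $\varphi(H)$. Formula (5.2), with $B$ and $B'$ exchanged, shows that $H_C^{B',B}$ is the action of $\theta_\lambda^{m^2s^2}\tau_-\varphi(H)$. Taking adjoints once more, $H_C^{B,B'}$ is the action of
$$\theta_\lambda^{m^2s^2}\,\varphi\tau_-\varphi(H)=\theta_\lambda^{m^2s^2}\,\tau_+(H).$$
Finally, $\tau_+$ sends $(r-s,s)^T$ to $(r,s)^T$, and $s^2+(r-s)s=rs$. ∎

*Proof of Theorem B.* Apply Proposition 5.1 to the vector $1\in V$ at each stage of Section 2.2. This gives
$$F_{B_{i-1}}(C_{i-1})=\theta_\lambda^{\,m_i^2r_is_i}\;\gamma_{r_i,s_i}\big(F_{B_i}(C_i)\big)\cdot1 .$$
At the last stage $C_\ell$ is smooth and transversal to $B_\ell$. By Theorem A,
$$F_{B_\ell}(C_\ell)=P_\lambda^\flat=P^\flat_\lambda(t^{-\rho})\,f_\ell .$$
Hence $F_{B_0}(C)=P^\flat_\lambda(t^{-\rho})\,\theta_\lambda^\sigma f_0$. Evaluate at $t^{-\rho}$. ∎

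## 6 Modules over plane curve singularities

Let $G=\mathrm{PGL}_N$ and $\lambda=\omega_c$ with $c<N$. Then $h=N$, and $P^\flat_\lambda(t^{-\rho})=1$ because $\lambda$ is minuscule. Put $R=A/f$, $O=O_C$ and $K=K_C$.

The space $X(C)$ is the Grassmannian of $c$-dimensional quotients of $K^N$, and $\omega$ is its $\mathrm{GL}_N(O)$-invariant probability measure. A point is represented by vectors $v_1,\dots,v_N\in O^c$ that span $O^c$ over $O$, uniquely up to $\mathrm{GL}_c(O)$. They generate a standard module $M=\sum_iRv_i$. The bundle $\mathcal P$ is induced from the free $A$-module $L=\ker(A^N\to M)$.

**Lemma 6.1.** $n(\mathcal P)=c\delta-d(M)$.

*Proof.* The lattices $\operatorname{End}A^N$ and $\operatorname{End}L$ contain the same scalars, so we may compute the index in $\mathfrak{gl}_N$. Both contain $\operatorname{Hom}(A^N,L)$. The respective quotients are
$$M^N\qquad\text{and}\qquad \operatorname{Ext}^1_A(M,L)=f^{-1}\operatorname{Hom}_R(M,R)\otimes_AL .$$
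The first has volume $t^{Nd(M)}$.

For the second, write the point as $\kappa f^\lambda$, where $\kappa\in\mathrm{GL}_N(\hat A_C)$ reduces into $\mathrm{GL}_N(O)$. The standard measure uses the basis of $L\otimes K$ given by the columns of $\kappa f^\lambda$. An $A$-basis of $L$ has determinant in $f^cA^\times$. So the two bases differ by a matrix whose determinant is a unit of $O$, and they define the same Haar measure. The second volume is therefore $(\operatorname{vol}\operatorname{Hom}_R(M,R))^N$, where $\operatorname{Hom}_O(O^c,O)$ has volume $1$.

The ring $R$ is Gorenstein. Its conductor has colength $2\delta$ in $O$, and $\operatorname{Hom}_R(-,R)$ preserves colengths of torsion-free modules. Hence $\operatorname{vol}\operatorname{Hom}_R(M,R)=t^{2c\delta-d(M)}$. The index is $t^{-2N(c\delta-d(M))}$. ∎

*Proof of Theorem C.* A Haar-random $N$-tuple in $O^c$ lies in a given standard module $M$ with probability $t^{Nd(M)}$. By Nakayama's lemma, it then generates $M$ with probability $\prod_{j=0}^{\operatorname{rk}M-1}(1-t^{N-j})$. It spans $O^c$ over $O$ with probability $\prod_{j=0}^{c-1}(1-t^{N-j})$. Lemma 6.1 now gives
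$$Z(C)=(qt^N)^{c\delta}\sum_{M\ \mathrm{standard}}q^{-d(M)}\prod_{j=c}^{\operatorname{rk}M-1}(1-t^{N-j}).$$
The sum is finite, since every standard module contains the conductor times $O^c$.

Let $\mathcal H^{\mathrm{mot}}$ denote the right side of Theorem C. By Theorem B,
$$\theta_{\omega_c}^{\,\sigma}\,JD_C(\omega_c;q,t)=t^{c(N-c)\delta}\;\mathcal H^{\mathrm{mot}}(q,t,-t^N). \tag{6.1}$$

It remains to check the normalisation. Every standard module contains a free standard submodule, and the latter has colength $c\delta$. So $d(M)\le c\delta$, with equality exactly for free modules. The number of these is
$$[\mathrm{GL}_c(O):\mathrm{GL}_c(R)]=t^{-c^2\delta}.$$
Thus $\mathcal H^{\mathrm{mot}}$ is a polynomial in $q$ whose coefficient of $q^0$ is $1$.

The same holds over every finite extension of $\mathbb F$, with unchanged Newton pairs, and hence for infinitely many values of $t$. So the monomial in (6.1) is the one that normalises $JD_C$ to have constant term $1$.

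It follows that $\mathcal H_C(\omega_c;q,t,a)$ and $\mathcal H^{\mathrm{mot}}(q,t,a)$ agree at $a=-t^N$ for all large $N$. Both are polynomials in $a$, so they coincide. ∎
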